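\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ver}{\mathrm{Ver}_p}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bG}{\mathbf G}
\newcommand{\one}{\mathbf 1}
\newcommand{\sO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
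\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\tH}{\widehat H}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Tameness and local vanishing for $F$-pure quotients]{Tameness and local vanishing for $F$-pure quotients of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\tolerance=9999

\begin{abstract}
We show that a $d$-dimensional $F$-pure quotient of a normal complete intersection, by a finite group scheme acting freely in codimension one, is tame and Cohen--Macaulay in characteristic $p>d+3$. For $d\geq4$, we prove that Grauert--Riemenschneider vanishing holds for all $F$-pure quotient singularities of dimension $d$ if and only if $p>d+3$. In particular, it fails for an $F$-pure fourfold in characteristic seven.
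\end{abstract}

\maketitle

\section{Introduction}

Kawakami \cite{Kaw26} proved that normal $F$-pure threefolds satisfy Grauert--Riemenschneider vanishing in characteristic $p>5$. This article asks what replaces that bound in dimension $d$. For quotient singularities the answer is $p>d+3$, which is the condition $p>5$ again when $d$ is two or three.

\subsection{Tameness}
Wild group actions are a basic source of failures of local vanishing. Totaro's threefold $\Gm^3/(\Z/2\Z)$ in characteristic two is terminal and $F$-pure, but it is not Cohen--Macaulay and violates Grauert--Riemenschneider vanishing \cite{Tot19,BBK}. Without $F$-purity, there are terminal wild quotients that are not Cohen--Macaulay already in dimension about $\sqrt{2p}$ \cite{Yas19}; see \cite{Tot24,Pos25} for further examples.

Our first theorem says that $F$-purity excludes wild quotients unless the dimension is almost $p$. The variety on which the group acts may have arbitrary normal complete intersection singularities.

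\begin{theo}[Tameness]\label{thm:tame}
Let $k$ be an algebraically closed field of characteristic $p$. Let $S$ be a complete normal local complete intersection $k$-algebra of dimension $d$ with residue field $k$. Let a finite $k$-group scheme $\bG$ act on $\Spec S$, fixing the closed point and freely in codimension one.

If $S^{\bG}$ is $F$-pure and $p>d+3$, then $\bG$ is linearly reductive. In particular, $S^{\bG}$ is Cohen--Macaulay.
\end{theo}

In dimension two, this should be compared with Hara's theorem that klt surfaces are $F$-regular for $p>5$ \cite{Har98}.

\subsection{Grauert--Riemenschneider vanishing and logarithmic extension}
When $S$ is regular, we obtain analogues of \cite[Theorems A, C, and D]{Kaw26} in every dimension. Our quotient singularities need not be isolated, and the actions need not be linear (Definition \ref{def:quotient}).

\begin{theo}[Local vanishing]\label{thm:GR}
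Let $X$ be an $F$-pure variety of dimension $d$ with quotient singularities over an algebraically closed field of characteristic $p>d+3$. Then
\[
R\pi_*\omega_Y=\omega_X\quad\text{and}\quad R\pi_*\sO_Y=\sO_X
\]
for every resolution $\pi\colon Y\to X$. Moreover, $X$ is locally Frobenius liftable and satisfies logarithmic extension for forms of every degree.
\end{theo}

The vanishing for $\omega_Y$ extends to sharply $F$-pure pairs having a suitable crepant model with quotient singularities (Corollary \ref{cor:pairs}). For logarithmic extension on general $F$-pure varieties, including counterexamples in dimension at least $2p-1$, see \cite{Kaw26b}.

\subsection{Optimality of the bound}
The bound in Theorems \ref{thm:tame} and \ref{thm:GR} cannot be improved in any dimension $d\geq4$.

\begin{theo}[Optimality]\label{thm:sharp}
Let $k$ be an algebraically closed field of characteristic $p>0$.
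\begin{enumerate}
\item[\textup{(1)}] Suppose that $p\geq7$, and set $d=p-3$. There is an $F$-pure $d$-fold $X$ over $k$ with an isolated canonical quotient singularity which is not Cohen--Macaulay. It admits a resolution, and every resolution $\pi\colon Y\to X$ satisfies
\[
R^j\pi_*\omega_Y\neq0\quad\text{for all }1\leq j\leq d-2.
\]
\item[\textup{(2)}] Whenever $d\geq4$ and $p\leq d+3$, there is an $F$-pure $d$-fold over $k$ with quotient singularities which is not Cohen--Macaulay and has a resolution violating Grauert--Riemenschneider vanishing.
\end{enumerate}
\end{theo}

Taking $p=7$, we see that \cite[Theorem A]{Kaw26} is false for fourfolds. The singularity in (1) is the quotient of the moduli space $M_{0,p}$ by the cyclic permutation of the marked points. For $p=5$, this construction gives Artin's wild $E_8$-singularity \cite{Art77}, which Totaro used in \cite{Tot24}.

\subsection{Wild automorphisms preserving a Frobenius splitting}
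Theorem \ref{thm:tame} rests on the following statement, in which the residue field is arbitrary.

\begin{theo}[Fixed loci]\label{thm:fixed}
Let $(S,\m)$ be a Noetherian local complete intersection ring of characteristic $p\geq7$ and dimension $c\geq1$. Let $\sigma$ be an automorphism of order $p$ such that the ideal generated by the elements $\sigma(a)-a$, $a\in S$, is $\m$-primary. If $\sigma$ commutes with a Frobenius splitting of $S$, then $c\geq p-3$.
\end{theo}

The proof uses neither resolutions nor the minimal model program. The tangent complex of $S$ at the fixed point defines a Lie algebra in the Verlinde category $\Ver$, and the splitting provides an averaging operator for it. As in the lemmas of Maschke and Whitehead, averaging makes derivations inner. Applying this to the canonical action of $\mathfrak{sl}_2$ on $\Ver$ gives the bound, and the number $3$ in it is $\dim\mathfrak{sl}_2$. Linearly reductive Lie algebras in $\Ver$ and this canonical action are studied in \cite{CEN25,EH26,New26}; we prove directly the fact that we need.

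We do not prove Grauert--Riemenschneider vanishing for arbitrary $F$-pure singularities when $p>d+3$, nor for arbitrary strongly $F$-regular singularities, where it is known in dimension three \cite{BKR}. Theorem \ref{thm:sharp} shows that no general theorem for $F$-pure $d$-folds with $d\geq4$ can have a better bound.

\section{Preliminaries}

\subsection{Notation and terminology}
We fix an algebraically closed field $k$ of characteristic $p>0$.
\begin{enumerate}
\item Varieties are integral, separated, and of finite type over $k$. A \emph{resolution} is a projective birational morphism from a smooth variety.
\item A \emph{Frobenius splitting} of a ring $S$ is an $S$-linear map $\varphi\colon F_*S\to S$ with $\varphi(1)=1$. An $F$-finite local ring is \emph{$F$-pure} if it has one, and a variety is $F$-pure if its local rings are.
\item We write $G=\Z/p\Z=\langle\sigma\rangle$ and $\Tr=1+\sigma+\dots+\sigma^{p-1}$. Tate hypercohomology of bounded complexes is denoted by $\tH^*(G,-)$.
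\item A \emph{Lie algebra} in a linear symmetric monoidal category is an object with an antisymmetric bracket satisfying the Jacobi identity. For $j<p$, we regard $\Sym^jM$ as the direct summand of $M^{\otimes j}$ cut out by the symmetrizer.
\end{enumerate}

\subsection{Quotient singularities}

\begin{defn}\label{def:quotient}
A variety $X$ has \emph{quotient singularities} if its completed local ring at every closed point has the form $k[[x_1,\dots,x_d]]^{\bG}$, where $\bG$ is a finite group scheme fixing the closed point and acting freely in codimension one.
\end{defn}

A finite group scheme over $k$ decomposes as $\bG=\bG^\circ\rtimes\Gamma$, where $\Gamma=\bG(k)$. By a theorem of Nagata, it is linearly reductive if and only if $\bG^\circ$ is diagonalizable and $p\nmid|\Gamma|$; see \cite{LMM}.

We use the following result of Chatzistamatiou and R\"ulling. Here a \emph{tame quotient} is a normal variety admitting a finite surjection of degree prime to $p$ from a smooth variety.

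\begin{thm}[{\cite[Theorem 1 and Section 4]{CR11}}]\label{thm:CR}
Let $\pi_1\colon Y_1\to X$ and $\pi_2\colon Y_2\to X$ be proper birational morphisms from tame quotients. Then $R^j\pi_{1*}\sO_{Y_1}\cong R^j\pi_{2*}\sO_{Y_2}$ and $R^j\pi_{1*}\omega_{Y_1}\cong R^j\pi_{2*}\omega_{Y_2}$ for all $j$.
\end{thm}

\subsection{The Verlinde category}
Let $\kappa$ be an algebraically closed field of characteristic $p\geq5$. The category $\Ver$ is the quotient of the category of finite-dimensional $\kappa[G]$-modules by the negligible morphisms. We recall the following facts from \cite{Ost20}.

It is a semisimple symmetric tensor category. Its simple objects $L_1=\one,L_2,\dots,L_{p-1}$ are the images of the Jordan blocks of sizes $1,\dots,p-1$. We have $\dim L_m=m\in\kappa$ and $L_{p-1}\otimes L_{p-1}\cong\one$. It is also the quotient of the category of tilting $\mathrm{SL}_2$-modules by the negligible morphisms, with $L_m$ corresponding to the simple module of dimension $m$.

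\subsubsection{Complexes}
The stable module category of $\kappa[G]$ is the quotient of $D^b(\kappa[G]\text{-mod})$ by the perfect complexes \cite{Ric89}. Morphisms factoring through projective modules are negligible, so we obtain a $\kappa$-linear symmetric monoidal functor
\[
\Phi\colon D^b(\kappa[G]\text{-mod})\to\Ver.
\]
Such a functor preserves categorical dimensions. Hence
\begin{equation}\label{eq:dim}
\dim\Phi(C)=\sum_i(-1)^i\dim_\kappa H^i(C)\quad\text{in }\kappa.
\end{equation}

\subsubsection{The canonical derivation}
The adjoint representation $\mathfrak{sl}_2$ is a tilting module with image $L_3$. The action maps $\mathfrak{sl}_2\otimes T\to T$ of tilting modules therefore descend to morphisms
\[
\delta_M\colon L_3\otimes M\to M\qquad(M\in\Ver),
\]
which are natural in $M$ and satisfy the Leibniz rule for tensor products. The Casimir operator acts on $L_m$ by a nonzero constant times $m^2-1$. Thus
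\begin{equation}\label{eq:delta}
\delta_{L_m}\neq0\quad\text{for }2\leq m\leq p-2.
\end{equation}

\subsubsection{Straightening}
Let $\fl$ be a Lie algebra in an idempotent complete $\kappa$-linear symmetric monoidal category. Let $\iota\colon\fl\to A$ be a morphism to an associative algebra taking brackets to commutators. For $j<p$, multiplication gives morphisms $s_j\colon\Sym^j\fl\to A$.

By repeatedly using $xy=yx+[x,y]$, a product can be rewritten as its symmetrization plus shorter products. By induction, for $j+1<p$ we obtain morphisms $b_{ij}\colon\fl\otimes\Sym^j\fl\to\Sym^i\fl$ such that
\begin{equation}\label{eq:straight}
\iota\cdot s_j=\sum_{i=1}^{j+1}s_i\circ b_{ij}.
\end{equation}
The $b_{ij}$ are given by universal formulas, independent of $A$ and of the category. The morphism $b_{j+1,j}$ is the multiplication of the symmetric algebra, and each term of $b_{ij}$ involves $j+1-i$ brackets. We set $b_{ij}=0$ for $i>j+1$.

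\section{Proof of main theorems}

We prove Theorem \ref{thm:fixed} first, deduce Theorems \ref{thm:tame} and \ref{thm:GR}, and then construct the examples.

\subsection{Wild automorphisms preserving a Frobenius splitting}
The first lemma says that a nonzero Lie algebra in $\Ver$ has no averaging operator of small degree.

\begin{lem}\label{lem:Ver}
Let $\fl$ be a Lie algebra in $\Ver$. Suppose that there are morphisms $\lambda_j\colon\one\to\Sym^j\fl$ for $0\leq j\leq p-4$ such that $\lambda_0=\id$ and
\begin{equation}\label{eq:integral}
\sum_jb_{ij}\circ(\id_\fl\otimes\lambda_j)=0\quad\text{for all }i\geq1.
\end{equation}
Then $\fl=0$.
\end{lem}

\begin{proof}
We first show that every simple summand $M=L_m$ of $\fl$ satisfies $m\geq4$. Write $\fl=M\oplus M'$, and let $j$ be maximal with $\lambda_j\neq0$. Choose a nonzero component
\[
\lambda\colon\one\to\Sym^rM\otimes\Sym^{j-r}M'
\]
of $\lambda_j$. By \eqref{eq:integral} for $i=j+1$, the symmetrizer of $M^{\otimes(r+1)}$ kills $\id_M\otimes\lambda$. The partial trace of this symmetrizer over the first factor is $\frac{m+r}{r+1}$ times the symmetrizer of $M^{\otimes r}$. Therefore $(m+r)\lambda=0$, so $p$ divides $m+r$ and $m\geq p-r\geq4$.

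Next, naturality and the Leibniz rule show that $\delta_\fl$ is a derivation of the bracket. Hence $N\coloneqq\fl\oplus L_3$ is an $\fl$-module, with action given in the notation of elements by
\[
x\cdot(y,D)=([x,y]+\delta_\fl(D\otimes x),\,0).
\]
Apply \eqref{eq:straight} to the algebra $N\otimes N^\vee$, and consider the endomorphism $\Lambda_N\coloneqq\sum_js_j\circ\lambda_j$ of $N$. By \eqref{eq:integral}, $\fl$ acts by zero on the image of $\Lambda_N$. Since $\lambda_0=\id$ and $\fl\cdot N\subseteq\fl$, the restriction of $\Lambda_N$ to $L_3$ has the form $(a,\id)$ for some $a\colon L_3\to\fl$. We have $a=0$ because $L_3$ is not a summand of $\fl$. Thus $\fl$ kills $L_3\subseteq N$, which means that $\delta_\fl=0$.

By \eqref{eq:delta} and the first paragraph, $\fl$ is a direct sum of copies of $L_{p-1}$. Then $\fl\otimes\fl$ is a direct sum of copies of $\one$, so the bracket vanishes. Now \eqref{eq:integral} for $i=1$ reads $\id_\fl=0$.
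\end{proof}

In the next two lemmas, $S$ and $\sigma$ are as in Theorem \ref{thm:fixed}, and $\varphi$ is a Frobenius splitting commuting with $\sigma$. The group $G$ acts trivially on $\kappa\coloneqq S/\m$. Since $S$ is Gorenstein, $E\coloneqq H^c_\m(S)$ is injective and has a one-dimensional socle. The action of $G$ on the socle is $\kappa$-linear, hence trivial. Therefore
\[
I\coloneqq\RHom_S(\kappa,S)\cong(0:_E\m)[-c]\cong\kappa[-c]
\]
in the derived category of $G$-equivariant $S$-modules. The quotient map $S\to\kappa$ induces a morphism $I\to S$, and we denote the composite $I\to S\to\kappa$ by $e$.

The following is the only step of the proof of Theorem \ref{thm:fixed} that uses $\varphi$.

\begin{lem}\label{lem:key}
The class of $1$ lies in the image of $\tH^0(G,I)\to\tH^0(G,S)$.
\end{lem}

\begin{proof}
Let $\p\neq\m$ be a prime ideal. The maps $a\mapsto\sigma^i(a)\bmod\p$ for $0\leq i<p$ are pairwise distinct, so $\Tr(S)\not\subseteq\p$ by linear independence of characters. Since $\Tr(S)\subseteq\m$, there are $t_1,\dots,t_r\in\Tr(S)$ generating an $\m$-primary ideal.

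A localization of $S$ at a nonempty product of the $t_i$ contains an element of trace one, and so has no Tate cohomology. The \v Cech complex then shows that $E[-c]=R\Gamma_\m(S)\to S$ induces an isomorphism
\[
\tH^{-c}(G,E)\cong\tH^0(G,S).
\]
This isomorphism commutes with the maps induced by $\varphi$. Let $\gamma$ correspond to $1$, so that $\varphi(\gamma)=\gamma$.

For $n\gg0$, the class $\gamma$ comes from the submodule $(0:_E\m^{[p^n]})$. For $x$ in this submodule and $a\in\m$, we have
\[
a\varphi^n(x)=\varphi^n(a^{p^n}x)=0.
\]
Thus $\gamma=\varphi^n(\gamma)$ comes from $(0:_E\m)$, as required.
\end{proof}

\begin{lem}\label{lem:field}
If $c\leq p-2$, then the completion of $S$ has a coefficient field consisting of $G$-invariant elements.
\end{lem}

\begin{proof}
Let $\kappa_0\subseteq\kappa$ be the residue field of $S^G$. Taking norms shows that $\kappa^p\subseteq\kappa_0$. The morphism $e$ induces an additive map
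\[
u\colon\kappa=\tH^{-c}(G,\kappa)\to\tH^0(G,\kappa)=\kappa.
\]
It is nonzero by Lemma \ref{lem:key}. It takes values in $\kappa_0$ because it factors through $\tH^0(G,S)$.

We regard $e$ as an element of $H^c(G,\tau^{\leq c}\RHom_S(\kappa,\kappa))$. For $z\in\kappa$, the commutator with multiplication by $z$ is a $G$-equivariant endomorphism $\ad z$ of $\tau^{\leq c}\RHom_S(\kappa,\kappa)$. It vanishes on cohomology, since left and right multiplication by $z$ on $\Ext^i_S(\kappa,\kappa)$ both agree with the action of a lift of $z$ to $S$. The cohomology lies in $c+1$ degrees, so $(\ad z)^{c+1}=0$ in the derived category. In particular $(\ad z)^{p-1}u=0$, that is,
\[
\sum_{j=0}^{p-1}(-1)^j\binom{p-1}{j}z^{p-1-j}u(z^jy)=0\quad\text{for all }y\in\kappa.
\]
If $z\notin\kappa_0$, then $1,z,\dots,z^{p-1}$ are linearly independent over $\kappa_0$, and we get $u=0$. Hence $\kappa_0=\kappa$.

Since $\kappa$ is formally smooth over $\mathbb F_p$, its identity map lifts to compatible homomorphisms $\kappa\to S^G/(\m^n\cap S^G)$. Their limit is the required coefficient field.
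\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Suppose that $c\leq p-4$. Completing $S$ does not change $e$. By Lemma \ref{lem:field}, we may thus assume that $S$ is an augmented $\kappa$-algebra with a $\kappa$-linear action of $G$. We work in the derived category $D$ of $\kappa[G]$-modules. By Lemma \ref{lem:key}, the class $e\in H^c(G,\kappa)$ is a unit of the ring $\tH^*(G,\kappa)$. Hence $e\colon I\to\kappa$ becomes an isomorphism in the stable module category.

\medskip
\noindent\textit{Step 1: The Ext algebra.}
Let $B=\bigoplus_{i\geq0}\m^{\otimes_\kappa i}[i]$ be the reduced bar construction of $S$. With deconcatenation and the shuffle product, it is a commutative differential graded Hopf algebra on which $G$ acts. Its homology $\Tor^S(\kappa,\kappa)$ is finite-dimensional in each degree. Therefore
\[
A\coloneqq\Hom_\kappa(B,\kappa)\cong\RHom_S(\kappa,\kappa)
\]
is a bialgebra in $D$. Computed with the bar resolution of $\kappa$, the complex $\RHom_S(\kappa,M)$ is a left $A$-module, functorially in the equivariant $S$-module $M$. Thus $S\to\kappa$ induces a morphism of $A$-modules
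\[
\Lambda\colon I\to A,
\]
whose composite with the counit $A\to\kappa$ is $e$.

\medskip
\noindent\textit{Step 2: A Poincar\'e--Birkhoff--Witt decomposition.}
Let $B_+$ be the augmentation ideal of $B$, and let $B_+^2$ be its square for the shuffle product. Set
\[
Q\coloneqq\tau^{\geq-2}(B_+/B_+^2)\quad\text{and}\quad\g\coloneqq\Hom_\kappa(Q,\kappa).
\]
The projection $B\to Q$ induces a morphism $\iota\colon\g\to A$. This morphism is primitive, because the projection kills $\kappa$ and $B_+^2$.

We have $H^{-1}(Q)=\Tor_1$ and $H^{-2}(Q)=\Tor_2/(\Tor_1)^2$. Let $n$ be the embedding dimension of $S$. By Tate's theorem on complete intersections \cite{Tat57}, the algebra $\Tor^S(\kappa,\kappa)$ is the tensor product of an exterior algebra on $n$ generators of degree one and a divided power algebra on $n-c$ generators of degree two. Consequently,
\begin{equation}\label{eq:euler}
\dim H^1(\g)=n,\qquad\dim H^2(\g)=n-c,
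\end{equation}
and $\g$ has no other cohomology.

Let $s_j\colon\Sym^j\g\to A$ be given by multiplication. We claim that
\[
(s_j)_j\colon\bigoplus_{j=0}^{p-1}\Sym^j\g\to A
\]
is an isomorphism on cohomology in degrees less than $p$. Since $\iota$ is primitive, the image of $s_j$ annihilates products of more than $j$ elements of $\Tor_{>0}$. On products of exactly $j$ elements, it induces the natural pairing between $\Sym^jH^*(\g)$ and $\Sym^jH^*(Q)$, which is perfect for $j<p$. This gives injectivity. By Tate's theorem, the two sides have equal dimensions in each degree less than $p$, and the claim follows. In particular,
\begin{equation}\label{eq:PBW}
\bigoplus_{j=0}^{p-1}\Hom_D(C,\Sym^j\g)\xrightarrow{\ \cong\ }\Hom_D(C,A)\quad\text{for all }C\in D^{\leq p-1}.
\end{equation}

\medskip
\noindent\textit{Step 3: The bracket.}
Choose a positive integer $\ell$ which is a primitive root modulo $p$. Let $\psi\colon A\to A$ be the $\ell$-fold coproduct followed by the $\ell$-fold product. Primitivity of $\iota$ gives $\psi\circ s_j=\ell^js_j$.

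The commutator $\g\otimes\g\to A$ is primitive, so $\psi$ multiplies it by $\ell$. For $0\leq j\leq p-1$, the equality $\ell^j=\ell$ holds in $\kappa$ only when $j=1$. By \eqref{eq:PBW}, the commutator therefore factors uniquely through $\iota$. This defines an antisymmetric bracket on $\g$. The Jacobi identity holds after composing with $\iota$. Since $\g^{\otimes3}\in D^{\leq6}$ and $p\geq7$, it holds in $\g$ by \eqref{eq:PBW}.

\medskip
\noindent\textit{Step 4: Averaging.}
By \eqref{eq:PBW}, we can write $\Lambda=\sum_js_j\circ\lambda_j$ with $\lambda_j\colon I\to\Sym^j\g$. Here $\lambda_0=e$, and $\lambda_j=0$ for $j>c$ because $\Sym^j\g\in D^{\geq j}$.

Let $a\colon\g\otimes I\to I$ be the action. Since $\Lambda$ is $A$-linear, we have $\iota\cdot\Lambda=\Lambda\circ a$. As $\g\otimes I\in D^{\leq c+2}$, we may compare components by \eqref{eq:straight} and \eqref{eq:PBW}. This gives
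\[
e\circ a=0\quad\text{and}\quad\sum_jb_{ij}\circ(\id_\g\otimes\lambda_j)=\lambda_i\circ a\quad(i\geq1).
\]

Extend scalars to an algebraic closure of $\kappa$ and apply $\Phi$. The morphism $\Phi(e)$ identifies $\Phi(I)$ with $\one$, and hence $\Phi(a)=0$. Thus the Lie algebra $\Phi(\g)$ and the morphisms $\Phi(\lambda_j)$ satisfy the assumptions of Lemma \ref{lem:Ver}, so $\Phi(\g)=0$. On the other hand, \eqref{eq:dim} and \eqref{eq:euler} give $\dim\Phi(\g)=-c$, which is nonzero in $\kappa$. This is a contradiction.
\end{proof}

\begin{rem}\label{rem:hypotheses}
Neither of the two main assumptions can be dropped.
\begin{enumerate}
\item Let $G$ act on an ordinary elliptic curve $C$ by translation, and take the cone over $C$ with respect to an ample line bundle pulled back from $C/G$. For every $p$, this surface has an invariant splitting and an isolated fixed point. So Theorem \ref{thm:fixed} fails for general Gorenstein rings.
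\item A splitting determines a lifting modulo $p^2$, but liftability would not suffice. Let $e_i$ be the elementary symmetric polynomials in $p$ variables. The complete intersection curve $\{e_1=\dots=e_{p-2}=e_p=0\}\subseteq\A^p$ lifts to $\Z$ together with the cyclic permutation of the coordinates, and the origin is its only fixed point.
\end{enumerate}
\end{rem}

\subsection{Tameness}
To apply Theorem \ref{thm:fixed}, we lift a splitting from $S^{\bG}$ to $S$. The last step of the lifting is the usual transposition along a trace map; compare \cite{Car22}.

\begin{proof}[Proof of Theorem \ref{thm:tame}]
If $d\leq1$, then $\bG$ is trivial. We may thus assume that $d\geq2$, and hence that $p\geq7$. Write $\bG=\bG^\circ\rtimes\Gamma$, and set $T\coloneqq S^{\bG^\circ}$ and $R\coloneqq T^\Gamma=S^{\bG}$.

The extension $R\subseteq T$ of normal domains is \'etale in codimension one. Over the \'etale locus we have $T^{1/p}=T\otimes_RR^{1/p}$. By reflexivity, a splitting of $R$ therefore induces a splitting $\varphi$ of $T$ commuting with $\Gamma$.

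We show that $\bG^\circ$ is linearly reductive. Let $U\subseteq\Spec T$ be the open subset over which $\Spec S$ is a $\bG^\circ$-torsor. Its complement has codimension at least two. For $q=p^n\gg0$ we have $S\subseteq T^{1/q}$, so the torsor becomes trivial over $U^{1/q}$. Hence
\[
H^0(U,S\otimes_TT^{1/q})\cong T^{1/q}\otimes_kk[\bG^\circ]
\]
is an injective $\bG^\circ$-module. The map $\id\otimes\varphi^n$ exhibits $S$ as a direct summand of this module. Since the closed point is fixed, $k$ is a direct summand of $S$. Thus the trivial $\bG^\circ$-module is injective, and $\bG^\circ$ is linearly reductive. It is therefore diagonalizable.

Now $S$ is graded by the characters of $\bG^\circ$. Let $\tau\colon S\to T$ be the projection onto degree zero. It freely generates the $S$-module $\Hom_T(S,T)$, because this holds over $U$ and both modules are reflexive. By adjunction, there is a unique $S$-linear map $\varphi'\colon F_*S\to S$ such that
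\[
\tau\circ\varphi'=\varphi\circ F_*\tau.
\]
Uniqueness shows that $\varphi'$ commutes with $\Gamma$. We have $\tau(\varphi'(1))=1$, and $\tau$ maps the maximal ideal of $S$ into that of $T$. So $\varphi'(1)$ is a $\Gamma$-invariant unit, and $\varphi'(1)^{-1}\varphi'$ is a splitting of $S$ commuting with $\Gamma$.

Suppose that $\sigma\in\Gamma$ has order $p$. Let $\p$ be a minimal prime of the ideal generated by the elements $\sigma(a)-a$. Then $\p$ is $\sigma$-stable and $1\leq\dim S_\p\leq d<p-3$, contradicting Theorem \ref{thm:fixed}. Hence $p\nmid|\Gamma|$ and $\bG$ is linearly reductive. Finally, $R$ is a direct summand of the finite Cohen--Macaulay extension $S$, and so is Cohen--Macaulay.
\end{proof}

\subsection{Grauert--Riemenschneider vanishing and logarithmic extension}
We need the following consequence of Theorem \ref{thm:CR}. No freeness assumption is made in it.

\begin{lem}\label{lem:lrq}
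Let $X$ be a variety whose completed local rings at closed points are quotients of power series rings by finite linearly reductive group schemes fixing the closed point. Then $X$ is Cohen--Macaulay, and every resolution $\pi\colon Y\to X$ satisfies $R\pi_*\sO_Y=\sO_X$ and $R\pi_*\omega_Y=\omega_X$.
\end{lem}

\begin{proof}
The variety $X$ is normal and Cohen--Macaulay. By duality, it is enough to show that $R^j\pi_*\sO_Y=0$ for $j>0$. The actions are linearizable. By Artin approximation \cite[Corollary 2.6]{Art69}, each closed point of $X$ thus has a common \'etale neighborhood with the origin of a linear quotient $V/\bG$.

Write $\bG=\bG^\circ\rtimes\Gamma$, and let $V=V_1\oplus\dots\oplus V_r$ be the weight decomposition for $\bG^\circ$. The group $\Gamma$ permutes the summands. The product $V'$ of the blow-ups of the $V_i$ at the origin is the total space of a sum of $r$ line bundles on $\prod_i\PP(V_i)$. Therefore $V'/\bG^\circ$ is a bundle over $\prod_i\PP(V_i)$ whose fiber is the toric variety $\A^r/\bG^\circ$.

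Choose a smooth projective subdivision of the fan of this fiber which is invariant under $\Gamma$. It defines a $\Gamma$-equivariant resolution $Y_1\to V/\bG^\circ$. This is a toric resolution of an affine toric variety, so $H^j(Y_1,\sO_{Y_1})=0$ for $j>0$. Since $p\nmid|\Gamma|$, the same vanishing holds for the tame quotient $Y_1/\Gamma$. We conclude by applying Theorem \ref{thm:CR} to the base changes of $Y$ and $Y_1/\Gamma$ to the common \'etale neighborhood.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:GR}]
By Theorem \ref{thm:tame}, the group schemes in Definition \ref{def:quotient} are linearly reductive. The first assertion now follows from Lemma \ref{lem:lrq}. Varieties with quotient singularities by finite linearly reductive group schemes are locally Frobenius liftable and satisfy logarithmic extension in all degrees \cite[Theorem 2.12 and Theorem B]{Kaw22}. This gives the second assertion.
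\end{proof}

We can now follow the strategy of \cite{Kaw26}, with Theorem \ref{thm:GR} in place of the rationality of klt threefolds.

\begin{cor}\label{cor:pairs}
Let $(X,B)$ be a sharply $F$-pure pair of dimension $d<p-3$ such that $K_X+B$ is $\Q$-Cartier. Let $\rho\colon Z\to X$ be a projective birational morphism whose reduced exceptional divisor $E_Z$ supports a $\rho$-ample divisor and satisfies
\[
K_Z+\rho_*^{-1}B+E_Z=\rho^*(K_X+B).
\]
Suppose that $Z$ has quotient singularities and admits a resolution. Then $R^j\pi_*\omega_Y=0$ for all $j>0$ and every resolution $\pi\colon Y\to X$.
\end{cor}

\begin{proof}
Under these assumptions, \cite[Lemma 3.1]{Kaw26} and its proof show that $Z$ is $F$-pure and that $R^j\rho_*\omega_Z=0$ for $j>0$. Theorem \ref{thm:GR} then gives the assertion for a resolution factoring through $Z$, and Theorem \ref{thm:CR} gives it for all resolutions.
\end{proof}

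\subsection{Optimality of the bound}
We construct the examples together with a degeneration of $G$ to $\alpha_p$, which will provide their resolutions. The idea of stopping first at a model with toric singularities is taken from \cite{Tot24}.

Consider the finite flat subgroup scheme
\[
\cH\coloneqq\Spec k[s,t]/(t^p-s^{p-1}t)
\]
of the additive group over $\A^1=\Spec k[s]$. The section $t=s$ defines a homomorphism $G\times\A^1\to\cH$, which is an isomorphism where $s\neq0$. The fiber of $\cH$ over $s=0$ is $\alpha_p$.

Let $\cN\to\A^1$ parametrize the invertible functions $z$ on $\cH$ modulo scalars. For $p\geq5$, let $\cM\to\A^1$ parametrize the closed immersions $z\colon\cH\to\PP^1$ modulo $\PGL_2$. The group scheme $\cH$ acts on both by translation. We normalize $z$ by $z(0)=1$ in the first case, and by $z=t$ on $\{t(t-s)(t-2s)=0\}$ in the second. This gives coordinates
\begin{align*}
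z&=1+t(b_0+b_1t+\dots+b_{p-2}t^{p-2})&&\text{on }\cN,\\
z&=t+t(t-s)(t-2s)(b_0+b_1t+\dots+b_{p-4}t^{p-4})&&\text{on }\cM.
\end{align*}
In the second case, they are defined on the open subset where the normalized $z$ avoids $\infty$. We replace $\cM$ by the intersection of the $G$-translates of this subset.

Let $\cW$ be either $\cM$ or a fiber product of $n$ copies of $\cN$ over $\A^1$. Its relative dimension is $d=p-3$ or $d=n(p-1)$, respectively. It is an open subset of $\A^1\times\A^d$ containing the $G$-stable subsets $\{s=0\}$ and $\{b=0\}$.

Rescaling $s$ and $t$, and also the target in the case of $\cM$, defines an action of $\Gm$ commuting with $G$. We give $s$ weight $-1$. The coordinates $b_i$ then have positive weights $w_i$, namely $1,\dots,p-1$ on $\cN$ and $2,\dots,p-2$ on $\cM$.

Let $W$ be the fiber of $\cW$ over $s=1$, and let $x\in W$ be the point $b=0$. Thus $W$ is an affine open subset of $M_{0,p}$ or is the torus $(\Gm^p/\Gm)^n$, and $G$ acts by cyclic permutation. Set $\cW^\circ\coloneqq\cW\setminus\{b=0\}$. Then $W'\coloneqq\cW^\circ/\Gm$ is the weighted blow-up of $W$ at $x$ with weights $w_i$.

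\begin{lem}\label{lem:free}
The group scheme $\cH$ acts freely on $\cW^\circ$. In particular, $x$ is the only fixed point of $G$ on $W$.
\end{lem}

\begin{proof}
It suffices to examine the fibers of $\cN$ and $\cM$ over $s=1$ and $s=0$.

Let $z$ be a fixed point over $s=1$. For $\cN$, we have $z(t+1)=az(t)$ with $a^p=1$, so $z$ is constant. For $\cM$, we have $z(t+1)=g(z(t))$ for an element $g\in\PGL_2(k)$ of order $p$. Such an element is conjugate to a translation, so $z$ is equivalent to $t$.

Over $s=0$, suppose that the stabilizer of $z$ is $\alpha_p$. For $\cN$, this means that $\partial_tz=az$ for some $a\in k$. Since $\partial_t^p=0$, we get $a=0$ and $z=1$.

For $\cM$, it means that $\partial_t$ is the pullback under $z$ of a global vector field $\xi$ on $\PP^1$. As $z\equiv t\pmod{t^3}$, we have $\xi=(1+az^2)\partial_z$ for some $a\in k$. The global vector field $\xi^p$ vanishes to order $p$ at the origin, and is therefore zero. If $a\neq0$, then $\xi$ has two simple zeros and $\xi^p\neq0$. Hence $a=0$ and $z=t$.
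\end{proof}

\begin{prop}\label{prop:example}
Suppose that $d\geq3$, and set $X\coloneqq W/G$. Then the following hold:
\begin{enumerate}
\item[\textup{(1)}] $X$ is $F$-pure and $\omega_X\cong\sO_X$.
\item[\textup{(2)}] $X$ admits a resolution.
\item[\textup{(3)}] $X$ is not Cohen--Macaulay, and $R^j\pi_*\omega_Y\neq0$ for every resolution $\pi\colon Y\to X$ and all $1\leq j\leq d-2$.
\item[\textup{(4)}] If $\cW=\cM$, then $X$ is canonical.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We find a $G$-invariant generator $\theta$ of $\omega_W$ which is fixed by the Cartier operator $C$. On the torus, we take the standard logarithmic volume form.

For $M_{0,p}$, we use the Parke--Taylor form. On the space of $p$ distinct ordered points of $\PP^1$, the form
\[
\frac{dz_0\wedge\dots\wedge dz_{p-1}}{\prod_{i\in\Z/p\Z}(z_{i+1}-z_i)}
\]
is nowhere vanishing and is invariant under both $\PGL_2$ and $G$. Contracting it with a generator of $\bigwedge^3\mathrm{Lie}(\PGL_2)$ gives a $G$-invariant generator $\theta$ of $\omega_{M_{0,p}}$. In the coordinates with $(z_0,z_1,z_2)=(\infty,0,1)$, after rescaling we have
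\[
\theta=\bigwedge_{i=2}^{p-2}d\log(z_{i+1}-z_i).
\]
Thus $C(\theta)=\theta$.

In both cases, $f\mapsto C(f\theta)/\theta$ is a splitting of $W$ commuting with $G$, and it restricts to a splitting of $X$. Since $W\to X$ is \'etale in codimension one, $\theta$ generates $\omega_X$.

\smallskip
(2) Set $Z\coloneqq W'/G$. The morphism $\rho\colon Z\to X$ is projective and is an isomorphism over $U\coloneqq(W\setminus\{x\})/G$. Because $s$ is a nonzerodivisor, the invariants of $\cH$ and of $G$ on $\cW^\circ$ coincide. By Lemma \ref{lem:free}, the map $\cW^\circ\to\cQ\coloneqq\cW^\circ/G$ is then an $\cH$-torsor, so $\cQ$ is smooth.

We have $Z=\cQ/\Gm$. The stack $[\cQ/\Gm]$ has finite inertia, because the norms of the $b_i$ and the function $s$ are homogeneous of nonzero weight and have no common zero on $\cQ$. Near an orbit $\Gm/\mu_r$, a homogeneous lift of the coordinate of the orbit defines an equivariant map to $\Gm/\mu_r$ which is smooth along the orbit. Taking a fiber shows that $Z$ is locally a quotient of a smooth variety by $\mu_r$, as in Lemma \ref{lem:lrq}.

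By Bergh's destackification theorem \cite[Theorem 1.2]{Ber17}, a smooth stack with finite inertia and diagonalizable stabilizers acquires a smooth coarse space after a sequence of blow-ups and root constructions along smooth centers. This gives a resolution $g\colon Y\to Z$, and hence a resolution $\pi=\rho\circ g$ of $X$.

\smallskip
(3) By Theorem \ref{thm:CR}, we may use this resolution. By Lemma \ref{lem:lrq}, $Z$ is Cohen--Macaulay and $Rg_*\omega_Y=\omega_Z$. So for $j>0$, the module $R^j\pi_*\omega_Y=R^j\rho_*\omega_Z$ is Matlis dual to $H^{d-j}_E(Z,\sO_Z)$, where $E=Z\setminus U$. In view of the exact sequence
\[
H^i(Z,\sO_Z)\to H^i(U,\sO_U)\to H^{i+1}_E(Z,\sO_Z),
\]
it suffices to show that the first map is not surjective for $1\leq i\leq d-2$.

The weighted blow-up $W'\to W$ has no higher direct images of the structure sheaf, and $W$ has depth $d$ at $x$. Thus, for $i\leq d-2$, equivariant cohomology satisfies
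\[
H^i_G(W',\sO_{W'})\cong H^i_G(W,\sO_W)\cong H^i_G(W\setminus\{x\},\sO_W)\cong H^i(U,\sO_U).
\]
Choose a closed point $y$ of the exceptional divisor of $W'$. It is fixed by $G$, since $G$ acts trivially on $\{s=0\}$. Restriction to $y$ gives a map
\[
H^i_G(W',\sO_{W'})\to H^i(G,k)\cong k,
\]
which is split by the constant functions. On the image of $H^i(Z,\sO_Z)$, this map factors through the coherent cohomology of a point of $Z$, and so it vanishes for $i>0$. This proves the claim. It also shows that $H^1(U,\sO_U)\neq0$, so $X$ has depth two at its singular point.

\smallskip
(4) The projection $\cW|_{s\neq0}\cong W\times\Gm\to W$ is given by the functions $s^{w_i}b_i$. Therefore $\theta\wedge ds/s$ vanishes to order $\sum_iw_i-1$ along $\{s=0\}\subseteq\cW^\circ$.

The torsor $\cW^\circ\to\cQ$ is locally defined by an equation $t^p-s^{p-1}t=f$, so its ramification divisor is $(p-1)\{s=0\}$. On $\cQ$, the form thus vanishes to order
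\[
\sum_iw_i-p=\frac{p(p-3)}2-p\geq0.
\]
It follows that $\theta$ is a section of $\omega_Z=g_*\omega_Y$. Since $\theta$ generates $\omega_X$, the variety $X$ is canonical.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Assertion (1) is Proposition \ref{prop:example} for $\cW=\cM$. For (2), we start from this example when $p\geq7$. For $p=2,3,5$, we start from the fourfold obtained from $n=4,2,1$ copies of $\cN$, respectively. The product with an affine space of the appropriate dimension has the required properties.
\end{proof}

\subsection{An additional result on Calabi--Yau varieties}
We close with a global consequence of Theorem \ref{thm:fixed}.

\begin{thm}
Let $W$ be a normal projective globally $F$-split variety of dimension $d\geq2$ with local complete intersection singularities and $K_W\equiv0$. If $p>d+3$, then every automorphism of $W$ of order $p$ acts freely. In particular, if $p\nmid\chi(W,\sO_W)$, then $W$ has no automorphism of order $p$.
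\end{thm}

\begin{proof}
The space $\Hom(F_*\sO_W,\sO_W)\cong H^0(W,\sO_W((1-p)K_W))$ is one-dimensional. So the splitting of $W$ is unique and commutes with every automorphism. If an automorphism of order $p$ had a fixed point, then Theorem \ref{thm:fixed} at a generic point of its fixed locus would give $d\geq p-3$. Hence the action is free, and $\chi(W,\sO_W)=p\,\chi(W/G,\sO_{W/G})$.
\end{proof}

\end{document}
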